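\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Bbar}{\overline{B}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\PSL}{\operatorname{PSL}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}
\title{Covers of curves with prescribed inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Abhyankar's inertia conjecture for all inertia groups which contain a
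Sylow $p$-subgroup. In particular, the conjecture holds for every quasi-$p$ group
whose order is not divisible by $p^2$. More generally, for any finite group and
any curve in characteristic $p$, we construct Galois covers with a prescribed
inertia group of this kind at one point and prescribed tame inertia at the others,
subject only to the obstruction coming from the maximal prime-to-$p$ quotient. The
proof follows the reduction modulo $p$ of a cover in characteristic zero as its
branch points move.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{}
Let $k$ be an algebraically closed field of characteristic $p$. By a theorem of
Raynaud (\cite{ray94}), the Galois groups of connected \'etale covers of $\A^1_k$
are exactly the quasi-$p$ groups, that is, the finite groups generated by their
$p$-subgroups. Given such a group $G$, it is natural to ask which of its subgroups
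occur as inertia groups at infinity. An inertia group has the form
$I=P\rtimes C$, with $P$ a $p$-group and $C$ cyclic of order prime to $p$, and the
conjugates of $P$ generate $G$, because $\A^1_k$ has no non-trivial tame covers.
Abhyankar's inertia conjecture (\cite{abh01}; see also the survey \cite{hops}) is
the assertion that there are no other restrictions.

It follows from Raynaud's theorem and from results of Harbater and Pop
(\cite{har93}, \cite{pop95}) that a Sylow $p$-subgroup of $G$ always occurs. The
tame part $C$ has been harder to control: Abhyankar's lemma allows one to shrink
it, but not to enlarge it. Even when $p$ divides $|G|$ exactly once, so that $C$
is the only issue, the conjecture was to our knowledge known only for particular
groups. Bouw and Pries proved it for $\PSL_2(\F_p)$ and $A_p$ (\cite{bp}), Muskat
and Pries for $A_{p+2}$ with $p\equiv 2\pmod 3$ odd (\cite{mp}), and Das for
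several more alternating groups of degree at most $p+5$, mostly under congruence
conditions on $p$ (\cite{das}). These proofs depend on rigid triples or on explicit
equations.

In this paper we prove the conjecture for every $G$ and every $C$, whenever $P$ is
a Sylow $p$-subgroup (Corollary \ref{cor:sylow}). This settles it completely for
all groups whose order is not divisible by $p^2$ (Corollary \ref{cor:once}). We
make no use of the classification of finite simple groups. We do not prove the
conjecture when $P$ is smaller than a Sylow subgroup; see Remark \ref{rem:limits}.

In section \ref{patching} we prove a patching result, which allows us to cut a
disc out of a cover and replace it by a cover of the line with the same behaviour
along the boundary. The approximation argument used for this goes back to
\cite{ray94} and \cite{pop95}, and the operation reverses, in equal
characteristic, the construction of the auxiliary cover in \cite{ray99}. It shows
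in particular that if $S$ is a Sylow $p$-subgroup, then the tame generators of
inertia which occur for covers of $\A^1_k$ form a normal subgroup $R$ of
$N_G(S)/S$.

In section \ref{reduction} we recall some facts from \cite{ray94} about the
semistable reduction of covers, and we construct a one-parameter family of covers
in mixed characteristic. (The reduction of families of covers is studied in detail
for particular groups in \cite{bw}; we need only very coarse information.) In
section \ref{tails} we use this family to determine $R$. To each member of the
family in characteristic $p$ we attach a cyclic subgroup of $(N_G(S)/S)/R$, and we
show that its triviality is a locally constant condition. It is trivial when the
branch points stay apart, while we can arrange that it contains a given element
when they collide.

Finally, in section \ref{main} we deduce our main result, Theorem
\ref{thm:main}, which applies to any finite group and any curve. It refines
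Harbater's theorem (\cite{har94}) that the covers predicted by Abhyankar's
conjecture on affine curves can be taken to be tame at all but one point, by
specifying the inertia at every point.

\subsection{Notation}
Fix a prime $p$. If $G$ is a finite group, then $p(G)$ is the subgroup generated
by its $p$-subgroups. If $S$ is a Sylow $p$-subgroup, then $G=N_G(S)p(G)$ by the
Frattini argument. We write $a\sim b$ if $a$ and $b$ are conjugate.

Fix a compatible system of primitive $m$-th roots of unity in $\Fpbar$ for
$p\nmid m$; in mixed characteristic we use their Teichm\"uller lifts. If $x$ is a
closed point of a smooth curve over an algebraically closed field, we write
$\Gamma_x$ for the absolute Galois group of the completion of the function field
at $x$. Our choice gives a topological generator $\tau_x$ of the maximal
prime-to-$p$ quotient of $\Gamma_x$.

Let $X$ be a smooth projective connected curve. A \emph{$G$-cover} of $X$ is the
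normalisation of $X$ in a $G$-torsor over a dense open subset $U$. It need not be
connected. It corresponds to a conjugacy class of homomorphisms $\pi_1(U)\to G$,
whose image is the \emph{monodromy group}, and whose restriction to $\Gamma_x$ is
the \emph{local monodromy} at $x$. A cover for a subgroup of $G$ gives a $G$-cover
by induction.

We will use the following theorem of Grothendieck (\cite{sga1}, XIII, 2.12). Let
$X/k$ have genus $\gamma$, let $U=X\setminus\{x_0,\dots,x_n\}$, and suppose that
$p\nmid|G|$. Then homomorphisms $\pi_1(U)\to G$ correspond to tuples in $G$
satisfying
\begin{equation}\label{eq:relation}
[a_1,b_1]\cdots[a_\gamma,b_\gamma]\,h_0\cdots h_n=1,
\end{equation}
in such a way that the tuple generates the image and $h_i$ is conjugate to the
image of $\tau_{x_i}$.

\section{Patching}\label{patching}
\subsection{}
Let $G$ be a finite group, and let $X$ be a smooth projective connected curve over
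$k$.

\begin{defn}
Let $Q$ be a $p$-subgroup of $G$, and let $c\in N_G(Q)/Q$. A $G$-cover of $X$ has
\emph{type $(Q,c)$ at $x$} if some conjugate of its local monodromy at $x$ takes
values in $N_G(Q)$, maps the wild inertia subgroup into $Q$, and sends $\tau_x$ to
$c$ modulo $Q$.
\end{defn}

In this situation $c$ has order prime to $p$. We do not ask that the image of wild
inertia be all of $Q$. A cover has type $(1,g)$ at $x$ if it is tamely ramified
there with generator $g$, and type $(1,1)$ if it is unramified.

\begin{defn}
A \emph{tail of type $(Q,c;g)$} for $G$ is a $G$-cover of $\PP^1$ which is
unramified outside $0$ and $\infty$, and has type $(1,g)$ at $0$ and type
$(Q,c^{-1})$ at $\infty$.
\end{defn}

The name is taken from \cite{ray99}. The trivial cover is a tail of type
$(Q,1;1)$ for every $Q$, and if $g$ has order $m$ prime to $p$, then extracting an
$m$-th root of the coordinate gives a tail of type $(1,g;g)$.

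\begin{lemma}\label{lem:field}
Let $K/k$ be an extension of algebraically closed fields, and let $Y$ be a
$G$-cover of $X_K$ whose branch points lie in $X(k)$. Then there is a $G$-cover of
$X$ with the same monodromy group, and with the same inertia groups and types at
every point. In particular, the existence of a tail of a given type does not
depend on $k$.
\end{lemma}
\begin{proof}
The curve $Y$, its components, the action of $G$, the map to $X$ and the
ramification points are all defined over a finitely generated $k$-subalgebra of
$K$. After localising this algebra, we may assume that the components are smooth
and proper with geometrically connected fibres, that the ramification points
extend to disjoint sections with the same stabilisers in every fibre, and that we
have a $G$-torsor away from the branch points. The type at a ramification point is
determined by its stabiliser and the character by which this acts on the cotangent
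line, and the character is the same in every fibre. So we may take the fibre at
any $k$-point. For the last statement, apply this to $k/\Fpbar$.
\end{proof}

\subsection{}
Let $x_0,\dots,x_n$ be distinct points of $X$, and write
$X\setminus\{x_0,\dots,x_n\}=\Spec A$. Let $Q$ be a $p$-subgroup of $G$, put
$N=N_G(Q)$, and fix a homomorphism $\psi:\pi_1(\Spec A)\to N/Q$, which we also
regard as a torsor.

Let $K$ be the completion of an algebraic closure of $k((\epsilon))$, and put
$A_K=A\otimes_kK$. For $1\le i\le n$ choose a local parameter $u_i$ on $X$ at
$x_i$. It identifies the residue disc of $x_i$ in the rigid analytic curve
$X_K^{\mathrm{an}}$ with $\{|u_i|<1\}$. In this residue disc, let
\[D_i=\{|u_i|\le|\epsilon|\},\qquad C_i=\{|u_i|=|\epsilon|\},\]
and let $B_i$ be the affinoid algebra of $C_i$. The map $A\to B_i$ factors through
a continuous map $k((u_i))\to B_i$. Since poles at $x_0$ are allowed, the
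Riemann--Roch theorem shows that $A$ is dense in $\prod_{i\ge1}k((u_i))$. As
$K[u_i,u_i^{-1}]$ is dense in $B_i$, it follows that $A_K$ is dense in
$\prod_{i\ge1}B_i$.

\begin{lemma}\label{lem:lift}
For $1\le i\le n$, let $E_i$ be an $N$-torsor over $B_i$ which lifts the pullback
of $\psi$. Then there is an $N$-torsor $E$ over $A_K$ lifting $\psi$, whose
pullback to each $B_i$ is isomorphic to $E_i$, and whose inertia group at $x_0$
contains $Q$.
\end{lemma}
\begin{proof}
Let $Q=Q_0\supset Q_1\supset\dots$ be the lower $p$-central series. We construct
inductively a lift of $\psi$ to an $N/Q_j$-torsor, whose pullback to each $B_i$ is
isomorphic to $E_i/Q_j$ and whose inertia group at $x_0$ contains $Q/Q_j$. Suppose
that this has been done for some $j$, and put $M=Q_j/Q_{j+1}$. This is an
$\F_p[N/Q]$-module, so it defines via $\psi$ a local system on $\Spec A$.

Let $\tilde A/A$ be the connected Galois \'etale cover cut out by $\psi$, and let
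$\cM$ be the finite projective $A$-module of Galois invariants in
$M\otimes_{\F_p}\tilde A$. Let $\Phi$ be the endomorphism of $\cM$ induced by the
$p$-th power map of $\tilde A$. The Artin--Schreier sequence shows that for every
$A$-algebra $A'$ we have
\[H^1(A',M)=(\cM\otimes_AA')/(\Phi-1),\qquad H^2(A',M)=0.\]
Thus our torsor lifts to $N/Q_{j+1}$, and the pullback of a lift to $B_i$ differs
from $E_i/Q_{j+1}$ by a class in $H^1(B_i,M)$.

A basis of $M$ and the supremum norm on the reduced affinoid algebra
$\tilde A\otimes_AB_i$ give a Banach norm on $\cM\otimes_AB_i$, for which
$|\Phi(m)|=|m|^p$. If $|m|<1$, then $m=(1-\Phi)\sum_{l\ge0}\Phi^l(m)$ has trivial
class. By density, $H^1(A_K,M)\to\prod_iH^1(B_i,M)$ is therefore surjective, and
we can choose our lift to agree with each $E_i/Q_{j+1}$.

It remains to arrange that the inertia group at $x_0$ contains $M$. Let $k((v))$
be the completion of the fraction field of $\tilde A$ at a point above $x_0$, with
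ramification index $e$. Choose $b>0$ such that our lift is trivial on the $b$-th
ramification subgroup $J$ of the absolute Galois group of $K((v))$, in the upper
numbering. Each non-zero linear form $\chi:M\to\F_p$ gives a non-zero $A$-linear
map $\chi:\cM\to k((v))$. As $k$ is infinite, some $m\in\cM$ lies in the kernel of
none of these maps. For each large $l$ there is an $h\in A$ with a pole of order
$l$ at $x_0$, and then $\chi(hm)$ has a pole of order $el+d_\chi$, with $d_\chi$
independent of $l$. The positive integers whose prime-to-$p$ part is at most $b$
have density zero. So we can choose $l$ such that the prime-to-$p$ part $r_\chi$
of $el+d_\chi$ exceeds $b$ for every $\chi$.

Let $\lambda$ be a large power of $\epsilon$, and let $\xi\in H^1(A_K,M)$ be the
class of $\lambda hm$. It is trivial over each $B_i$. If
$\chi(hm)=\sum_ra_rv^{-r}$, then modulo Artin--Schreier equivalence
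$\lambda\chi(hm)$ is a polynomial in $v^{-1}$ with exponents prime to $p$, in
which the coefficient of $v^{-r_\chi}$ is
$\sum_{i\ge0}(\lambda a_{r_\chi p^i})^{1/p^i}$. This is non-zero, because
$\lambda$ is transcendental over $k$. Thus $\chi\circ\xi$ is non-trivial on $J$
for every $\chi$, so that $\xi(J)=M$. Twisting our lift by $\xi$ completes the
induction.
\end{proof}

We can now carry out the patching.

\begin{prop}\label{prop:patch}
Suppose that $\psi$ has type $(1,c_i)$ at $x_i$ for $1\le i\le n$, and type
$(Q'/Q,c_0)$ at $x_0$, where $Q'$ is a $p$-subgroup of $N$ containing $Q$. For
$1\le i\le n$, let $T_i$ be a tail of type $(Q,c_i;g_i)$ for $G$. Then there is a
$G$-cover $Y$ of $X$, unramified outside $x_0,\dots,x_n$, such that:
\begin{enumerate}
\item $Y$ has type $(1,g_i)$ at $x_i$ for $1\le i\le n$.
\item $Y$ has type $(Q',c_0)$ at $x_0$, and the corresponding inertia group
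contains $Q$.
\item The monodromy group of $Y$ contains a conjugate of the monodromy group of
each $T_i$, and a conjugate of a subgroup of $N$ which maps onto the image of
$\psi$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lem:field} it is enough to construct $Y$ over $K$. Let $t$ be the
coordinate on the base of $T_i$, and identify $D_i$ with the disc
$\{|t|\le|\epsilon|^{-1}\}$ by setting $t=u_i/\epsilon^2$. Then $T_i$ restricts to
a cover of $D_i$. Since $|t^{-1}|<1$ on $C_i$, the map $k[t,t^{-1}]\to B_i$
factors through $k((t^{-1}))$, so the restriction of $T_i$ to $C_i$ is induced
from the $N$-torsor $E_i$ given by its local monodromy at $\infty$. If $m$ is the
order of $c_i$, then $E_i/Q$ is obtained by extracting an $m$-th root of $t$, on
which $c_i$ acts by our chosen root of unity. The pullback of $\psi$ to $B_i$ has
the same description with $u_i$ in place of $t$. As $K$ is algebraically closed,
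the two are isomorphic, and Lemma \ref{lem:lift} provides an $N$-torsor $E$ over
$A_K$. We also write $E$ for the corresponding $N$-cover of $X_K$.

Let $V$ be the complement in $X_K^{\mathrm{an}}$ of the open discs
$\{|u_i|<|\epsilon|\}$. Then $V$ and the $D_i$ form an admissible covering, with
$V\cap D_i=C_i$. We glue $G\times^NE|_V$ to the $T_i|_{D_i}$ along the $C_i$. By
rigid GAGA the result is a $G$-cover $Y$ of $X_K$. Its local monodromy at $x_i$ is
that of $T_i$ at $0$, and its local monodromy at $x_0$ is that of $E$, which lifts
that of $\psi$. This gives (1) and (2).

The preimage of $V$ in a connected cover of $X$ defined over $k$ is the complement
of finitely many open discs lying in distinct residue discs, so it is connected.
The same is true of the preimage of $D_i$ in a component of $T_i$. Since the
stabiliser of a component of $Y$ contains the stabilisers of the components of its
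restrictions to $V$ and to the $D_i$, we obtain (3).
\end{proof}

\section{Reduction of covers}\label{reduction}
\subsection{}\label{models}
The material in this subsection is due to Raynaud (see section 6 of \cite{ray94},
and \cite{ray99}); we include the short proofs, as our models need not be minimal.
Let $H$ be a finite group, and let $\bigO$ be a complete discrete valuation ring
of characteristic zero whose residue field $\kappa$ is algebraically closed of
characteristic $p$. By a \emph{model} we mean a projective semistable curve
$\cY/\bigO$ with an action of $H$ and an $H$-invariant morphism to $\PP^1_\bigO$,
such that the generic fibre is a geometrically connected $H$-cover of $\PP^1$, and
its ramification points extend to disjoint sections of the smooth locus. Every
such cover has a model after a finite extension of $\bigO$.

If $Z$ is an irreducible component of $\cY_\kappa$, we write $D_Z$ for its
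stabiliser in $H$, and $I_Z$ for the normal subgroup of $D_Z$ which acts trivially
on $Z$. The stabiliser of a point $y$ is denoted by $H_y$.

\begin{lemma}\label{lem:local}
Let $\cY$ be a model, and let $y$ be a closed point of a component $Z$ of
$\cY_\kappa$.
\begin{enumerate}
\item $I_Z$ is a $p$-group.
\item If $y$ is the specialisation of a ramification point, then $H_y$ is the
stabiliser of that point. If $y$ is any other smooth point of $\cY_\kappa$, then
$H_y=I_Z$.
\item If $y$ is a node, then no element of $H_y$ exchanges the two branches.
\end{enumerate}
\end{lemma}
\begin{proof}
At a smooth point the completed local ring is $\bigO[[z]]$. An automorphism of
order prime to $p$ which is trivial on $\kappa[[z]]$ is trivial, as one sees by
averaging $z$. This proves (1). The first part of (2) holds because the
ramification points have distinct specialisations. If $y$ is smooth and
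$\sigma\in H_y\setminus I_Z$, then $\sigma(z)-z$ is a non-unit with non-zero
reduction. It therefore has a zero on the generic fibre, and this is a
ramification point specialising to $y$. Similarly, if $\sigma$ exchanges the
branches of a node with completed local ring $\bigO[[z,w]]/(zw-a)$, then
$\sigma(z)-z$ is a non-unit which is non-zero on both branches. This gives a
ramification point specialising to the node, which is impossible.
\end{proof}

By Proposition 10.3.48 of \cite{liu}, the quotient $\cX=\cY/H$ is semistable,
smooth points map to smooth points, and by (3) nodes map to nodes. Thus
$\cX_\kappa$ is a tree of projective lines, every $Z$ is smooth, and $Z/D_Z$ is a
projective line mapping radicially onto a component of $\cX_\kappa$. If $y\in Z$,
then $H_y\subset D_Z$ and $H_y/I_Z$ is an inertia group of $Z\to Z/D_Z$. So $H_y$
has a normal Sylow $p$-subgroup $P_y\supset I_Z$, with cyclic quotient.

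One component of $\cX_\kappa$ maps isomorphically to $\PP^1_\kappa$. We call this
component, and the components above it, \emph{central}. Any other component of
$\cX_\kappa$ has a unique node leading towards the central one. We say that a
closed point $y\in Z$ is \emph{outer} on $Z$ if it does not lie above this node;
all closed points of central components are outer. If $X'$ is the image of $Z$,
then contracting the other components of $\cX_\kappa$ gives a smooth model $\cX'$
of $\PP^1$. We let $\Delta(Z,y)$ be the open disc of points of $\PP^1$ which
specialise in $\cX'$ to the image of $y$. If $y$ is outer on $Z$ and lies on a
second component $Z'$, then the discs $\Delta(Z',y')$ with $y'$ outer on $Z'$ lie
in $\Delta(Z,y)$, and between them they contain all the branch points in
$\Delta(Z,y)$.

\begin{lemma}\label{lem:purity}
Suppose that $I_Z=1$, and let $y\in Z$. If $\Delta(Z,y)$ contains no branch point,
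then $Z\to X'$ is \'etale at $y$. If it contains exactly one, then the
ramification index of this branch point is prime to $p$, and $Z\to X'$ is tamely
ramified at $y$, with the same generator up to conjugacy in $H$.
\end{lemma}
\begin{proof}
The normalisation of $\cX'$ in the cover is \'etale over the generic point of
$X'$, since $I_Z=1$. The first statement follows from the purity of the branch
locus. In the second case the cover is \'etale near the image of $y$ away from a
section, along which it is tamely ramified because the generic characteristic is
zero. By Abhyankar's lemma (\cite{sga1}, XIII, 5.2 and 5.3) it is obtained locally
by extracting a root of order prime to $p$ of an equation for this section.
\end{proof}

\subsection{}
We now allow the branch points to move. Let $g,x,y_1,\dots,y_n$ be elements of
$H$ such that the $y_j$ generate $H$ and
\[gxy_1\cdots y_n=1.\]
Let $\Lambda$ be the ring of Witt vectors of $\Fpbar$, with fraction field $F$.
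Choose units $w_1,\dots,w_n\in\Lambda$ with distinct reductions, and put
\[B_0=\Spec\Lambda\Bigl[s,\prod_j(s-w_j)^{-1}\Bigr].\]
For any nodal curve over an algebraically closed field with an action of $H$ and
an invariant map to $\PP^1$, we call a component \emph{central} if it dominates
$\PP^1$, and we define $D_Z$ and $I_Z$ as before. We write $t$ for the coordinate
on $\PP^1$.

\begin{prop}\label{prop:family}
There is a normal integral scheme $B$, which is proper, surjective and generically
finite over $B_0$, and a semistable curve $\cY\to B$ with an action of $H$ and an
invariant morphism to $\PP^1_B$, with the following properties. Write $\Bbar$ for
the fibre of $B$ in characteristic $p$.
\begin{enumerate}
\item The generic fibre of $\cY$ is a geometrically connected $H$-cover, which is
unramified outside $0$, $1$ and the $w_j/s$, and whose inertia groups at these
points are generated by conjugates of $g$, $x$ and the $y_j$. Its ramification
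points extend to disjoint sections of the smooth locus.
\item There is a point $\beta\in B$ of characteristic zero, specialising to a
point of $\Bbar$, whose geometric fibre has a central component $Z$ with
$D_Z=\langle g,x\rangle$ and $I_Z=1$. The map $Z\to\PP^1$ is unramified outside
$0$, $1$, $\infty$, and an inertia group above $1$ is generated by $x$.
\item Every connected component of $\Bbar$ contains a point at which $s\ne0$.
\end{enumerate}
\end{prop}
\begin{proof}
The equation $t'=st$ defines a semistable model of $\PP^1$ over
$\overline{F}[[s]]$, whose special fibre consists of the $t$-line and the
$t'$-line, meeting at $t=\infty$, $t'=0$. By Riemann's existence theorem the
$t$-line has a connected $\langle g,x\rangle$-cover with generators $g$, $x$,
$(gx)^{-1}$ at $0$, $1$, $\infty$, and the $t'$-line has a connected $H$-cover
with generators $gx,y_1,\dots,y_n$ at $0,w_1,\dots,w_n$. Induce the first cover to
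$H$ and glue it equivariantly to the second. The generators on the two sides of a
node are inverse to each other, so the result is an admissible cover, and it
deforms over $\overline{F}[[s^{1/e}]]$ for some $e$ (\cite{wew}). The generic
fibre of the deformation is a connected $H$-cover with the branching described in
(1). As we are in characteristic zero, it descends, together with its ramification
points, to a finite extension $E$ of $F(s)$ inside the field $\Omega$ of Puiseux
series over $\overline{F}$.

Marking the ramification points, we obtain an $E$-point of a stack of marked
stable maps to $\PP^1$. This stack is proper over $\Lambda$ with finite diagonal
(\cite{ao}), so it receives a finite surjective morphism from a scheme
(\cite{ehkv}, Theorem 2.7). After enlarging $E$ inside $\Omega$, our point lifts
to this scheme. Let $B$ be the normalisation in $E$ of the closure of its image in
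the product of this scheme with $B_0$, and let $\cY$ be the resulting family of
stable maps. Schemes of isomorphisms of marked stable maps are finite and $B$ is
normal, so the action of $H$ extends to $\cY$. This gives (1).

The $s$-adic valuation on $\Omega$ has a centre $\beta$ on $B$. The geometric
fibre at $\beta$ is the stable map obtained from the admissible cover above, so it
has the required central component. The point $\beta$ lies above the generic point
of the section $s=0$ of $B_0$, so by properness it specialises to a point of
$\Bbar$. This gives (2).

Let $B\to B_1\to B_0$ be the Stein factorisation. Since $B_1$ is integral and
finite over the normal scheme $B_0$, the going-down theorem shows that every
irreducible component of its special fibre dominates the special fibre of $B_0$.
The map $B\to B_1$ is proper and surjective with connected fibres, so each
connected component of $\Bbar$ maps onto a connected component of the special
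fibre of $B_1$. This gives (3).
\end{proof}

Note that $\cY\to\PP^1_B$ is finite over an open subset which is dense in every
fibre. Over this subset it is the quotient by $H$, because $\PP^1_B$ is normal.
Consequently, in every geometric fibre $H$ permutes the central components
transitively, and $Z/D_Z\to\PP^1$ is purely inseparable for each central $Z$.

\begin{lemma}\label{lem:specialise}
Suppose that $b\in B$ specialises to $b'\in\Bbar$, and let $Z$ be a smooth central
component of the geometric fibre at $b$. Then there is a central component $Z'$ of
the geometric fibre at $b'$ such that:
\begin{enumerate}
\item $I_Z\subset I_{Z'}$ and $D_{Z'}\subset D_Z$.
\item If $D_1$ is a normal subgroup of $D_Z$ of index prime to $p$ which contains
$I_Z$, and $Z/D_1\to Z/D_Z$ is unramified outside $t=0$ and $t=\infty$, then
$D_{Z'}D_1=D_Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Pull the family back to a discrete valuation ring whose generic and closed points
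map to $b$ and $b'$. We may assume that its residue field $\kappa$ is
algebraically closed, and that its fraction field is large enough for $Z$ and the
functions $f$ below to be defined over it. By properness, the closure of $Z$
contains a central component $Z'$ of the special fibre. The family is smooth at
the generic point of $Z'$, so the local ring there is a discrete valuation ring,
whose fraction field is the function field of $Z$. In particular $Z'$ determines
$Z$, and (1) follows.

In (2), let $m$ be the index of $D_1$. The cover $Z/D_1\to Z/D_Z$ is cyclic, and
is generated by a function $f$ with $f^m=t$, on which $D_Z$ acts through a
faithful character of $D_Z/D_1$. The function $f$ is a unit at the generic point
of $Z'$. If the image of $D_{Z'}$ in $D_Z/D_1$ has order $m'$, then the reduction
of $f^{m'}$ is $D_{Z'}$-invariant, so it is purely inseparable over $\kappa(t)$.
It is also an $(m/m')$-th root of $t$, so $m'=m$.
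\end{proof}

\section{Existence of tails}\label{tails}
\subsection{}
Let $G$ be a finite group with Sylow $p$-subgroup $S$. Put $W=N_G(S)/S$, a group
of order prime to $p$, and let $W_0$ be the kernel of the surjection
$W\to G/p(G)$. Our aim in this section is to prove the following statement.

\medskip\noindent
$(\mathrm{T}_G)$ \emph{If $g\in G$ has order prime to $p$, and $c\in W$ has the
same image as $g$ in $G/p(G)$, then there is a tail of type $(S,c;g)$ for $G$.}
\medskip

If $S=1$ then a Kummer cover will do. Arguing by induction, we assume until the
end of the section that $S\ne1$, and that $(\mathrm{T}_L)$ holds for all groups
$L$ of smaller order than $G$. Let $R$ be the set of $c\in W$ for which there is a
tail of type $(S,c;1)$.

\begin{lemma}\label{lem:group}
If there is a tail of type $(S,c;g)$, and $r\in R$, then there is a tail of type
$(S,cr;g)$. The set $R$ is a normal subgroup of $W$.
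\end{lemma}
\begin{proof}
By Grothendieck's theorem there is a $W$-cover $\psi$ of $\PP^1$ which is
unramified outside $0$, $1$, $\infty$, with generators $c$, $r$, $(cr)^{-1}$ at
these points. Apply Proposition \ref{prop:patch} with $Q=Q'=S$ and $x_0=\infty$,
using tails of types $(S,c;g)$ and $(S,r;1)$ at $0$ and $1$. The result is a tail
of type $(S,cr;g)$. Thus $R$ is closed under multiplication. It contains $1$, and
it is stable under conjugation by definition.
\end{proof}

\begin{lemma}\label{lem:climb}
Let $Q\ne1$ be a $p$-subgroup of $G$, let $N=N_G(Q)$, and let $T$ be a Sylow
$p$-subgroup of $N$. Suppose that there is a tail of type $(Q,c;g)$, and that
$c'\in N_N(T)/T$ has the same image as $c$ in $N/p(N)$. Then there is a tail of
type $(T,c';g)$.
\end{lemma}
\begin{proof}
By $(\mathrm{T}_{N/Q})$ there is a tail $\psi$ of type $(T/Q,c';c)$ for $N/Q$.
Apply Proposition \ref{prop:patch} with $x_0=\infty$, $x_1=0$ and $Q'=T$.
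\end{proof}

\begin{lemma}\label{lem:some}
If $g\in G$ has order prime to $p$, then there is a tail of type $(S,c;g)$ for
some $c\in W$ with the same image as $g$ in $G/p(G)$.
\end{lemma}
\begin{proof}
We may assume that $g\ne1$. Choose $x\ne1$ in $S$, and take a model of a connected
$\langle g,x\rangle$-cover in characteristic zero with generators $g$, $x$,
$(gx)^{-1}$ at $0$, $1$, $\infty$. Lemma \ref{lem:purity}, applied to the branch
point $1$, shows that $I_Z\ne1$ if $Z$ is central. By Lemma \ref{lem:local} we
have $I_Z=1$ if a point above $0$ specialises to $Z$. Follow the path in
$\cX_\kappa$ from the central component to the specialisation of $0$, and let $X'$
be the first component above which the groups $I_Z$ are trivial. Choose a
coordinate on $X'$ for which $\infty$ is the node leading towards the central
component, and $0$ lies in the direction of the branch point $0$. By Lemma
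\ref{lem:purity}, a component above $X'$ gives a tail of type $(Q,c;g)$, where
$Q=P_y$ for a node $y$ above $\infty$. This group contains $I_Z$ for the other
component $Z$ through $y$, so $Q\ne1$.

If $Q$ is not a Sylow subgroup of $G$, then it is not a Sylow subgroup of
$N_G(Q)$, and the Frattini argument and Lemma \ref{lem:climb} allow us to enlarge
it. After repeating this and conjugating, we may assume that $Q=S$. The associated
$G/p(G)$-cover is tame and unramified outside $0$ and $\infty$, so the images of
$c$ and $g$ are conjugate. Conjugating $c$ in $W$, we can make them equal.
\end{proof}

\subsection{}
By Lemmas \ref{lem:group} and \ref{lem:some}, it remains to show that
$W_0\subset R$. The groups $I_Z$ which arise from models are not usually Sylow
subgroups, so we first extend the map $N_G(S)\to W/R$ to the normalisers of all
non-trivial $p$-subgroups. Similar compatible systems occur in the theory of
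endotrivial modules (see \cite{bal} and \cite{ct}).

\begin{prop}\label{prop:nu}
There are homomorphisms $\nu_Q:N_G(Q)\to W/R$, one for each non-trivial
$p$-subgroup $Q$ of $G$, such that $\nu_S$ is the natural projection, and:
\begin{enumerate}
\item $\nu_{hQh^{-1}}(hah^{-1})\sim\nu_Q(a)$ for all $h\in G$ and $a\in N_G(Q)$.
\item If $Q\subset Q'$ and $a$ normalises both $Q$ and $Q'$, then
$\nu_Q(a)\sim\nu_{Q'}(a)$.
\item If there is a tail of type $(Q,c;1)$, then $\nu_Q(c)=1$.
\end{enumerate}
\end{prop}
\begin{proof}
Any homomorphism to $W/R$ kills all $p$-subgroups, so (3) makes sense. We argue by
descending induction on $|Q|$. If $Q$ is a Sylow subgroup, we choose $h$ with
$Q=hSh^{-1}$ (taking $h=1$ if $Q=S$), and let $\nu_Q(a)$ be the image of
$h^{-1}ah$. The three properties are then clear, the last by the definition of
$R$.

Otherwise, put $N=N_G(Q)$, and choose a Sylow $p$-subgroup $T$ of $N$. It is
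strictly larger than $Q$. If $a\in N_N(T)\cap p(N)$, then Lemma \ref{lem:climb},
applied to the trivial tail of type $(Q,1;1)$, gives a tail of type $(T,aT;1)$. By
(3) for $T$ we have $\nu_T(a)=1$. Since $N=N_N(T)p(N)$, there is therefore a
unique homomorphism $\nu_Q:N\to W/R$ which agrees with $\nu_T$ on $N_N(T)$. Any
other choice of $T$ is conjugate to this one under $N$. So (1) for $T$ shows that
the conjugacy class of $\nu_Q(a)$ does not depend on the choice, and that (1)
holds for $Q$.

Given a tail of type $(Q,c;1)$, choose $c'\in N_N(T)/T$ with the same image as $c$
in $N/p(N)$. By Lemma \ref{lem:climb} there is a tail of type $(T,c';1)$, so
$\nu_Q(c)=\nu_T(c')=1$. This proves (3).

To prove (2) we may assume that $Q'\ne Q$. The group $N_{Q'}(Q)$ is normalised by
$a$ and is strictly larger than $Q$, so (2) is already known for
$N_{Q'}(Q)\subset Q'$. We may thus assume that $Q'\subset N$, and we use a second
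descending induction, on $|Q'|$. If $Q'$ is a Sylow subgroup of $N$, then (2)
follows from the definition of $\nu_Q$. If not, let $T'$ be a Sylow $p$-subgroup
of $N'=N_N(Q')$; it strictly contains $Q'$. Write $a=a'u$ with $a'\in N_{N'}(T')$
and $u\in p(N')$. Then
\[\nu_Q(a)=\nu_Q(a')\sim\nu_{T'}(a')\sim\nu_{Q'}(a')=\nu_{Q'}(a),\]
by the second and first inductive hypotheses respectively.
\end{proof}

\subsection{}
We now apply these homomorphisms to the reductions of covers.

\begin{lemma}\label{lem:null}
Let $H$ be a subgroup of $G$, let $\cY$ be a model as in section \ref{models}, and
let $y$ be an outer point on a component $Z$ with $I_Z\ne1$. Suppose that
$\Delta(Z,y)$ contains either no branch point, or a single branch point whose
ramification index is a power of $p$. Then $\nu_{I_Z}(H_y)=1$.
\end{lemma}
\begin{proof}
We use induction on the number of components of $\cX_\kappa$ which lie beyond the
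image of $y$. If $y$ is a smooth point of $\cY_\kappa$, then $H_y$ is a $p$-group
by Lemma \ref{lem:local}, and there is nothing to prove. So suppose that $y$ lies
on a second component $Z'$. By Proposition \ref{prop:nu}(2) it is enough to show
that $\nu_{P_y}(H_y)=1$.

Suppose first that $I_{Z'}=1$. By Lemma \ref{lem:purity}, the discs attached to
the outer points of $Z'$ contain no branch point, and $Z'$ is \'etale over its
image at all of these points. Thus $Z'$ gives a tail of type $(P_y,c;1)$ over
$\kappa$, where $c$ generates $H_y/P_y$. The result follows from Lemma
\ref{lem:field} and Proposition \ref{prop:nu}(3).

Now suppose that $I_{Z'}\ne1$, and let $D_1$ be the kernel of $\nu_{I_{Z'}}$ on
$D_{Z'}$. Then $Z'/D_1\to Z'/D_{Z'}$ is a connected Galois cover of a projective
line, of degree prime to $p$. By induction it is unramified at the images of the
outer points of $Z'$, that is, away from a single point. It is therefore trivial,
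so $\nu_{I_{Z'}}(H_y)=1$. By Proposition \ref{prop:nu}(2) again,
$\nu_{P_y}(H_y)=1$.
\end{proof}

\begin{prop}\label{prop:R}
We have $W_0\subset R$.
\end{prop}
\begin{proof}
Let $c\in W_0$, and lift it to an element $g\in N_G(S)\cap p(G)$ of order prime to
$p$. Choose $x\ne1$ in $S$, and put $H=p(G)$. We can write $(gx)^{-1}$ as a
product $y_1\cdots y_n$ of elements of $p$-power order, and after inserting pairs
$y,y^{-1}$ we may assume that the $y_j$ generate $H$. Let $\cY\to B$ be the family
given by Proposition \ref{prop:family}.

Let $b$ be a point of $\Bbar$. There is a map $\Spec\bigO\to B$, with $\bigO$ as
in section \ref{models}, taking the generic point to the generic point and the
closed point to $b$. So the geometric fibre at $b$ is the special fibre of a
model. The points $w_j/s$ do not reduce to $0$ or $1$. They all reduce to $\infty$
if $s(b)=0$, and they have distinct reductions otherwise. Let $Z$ be a central
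component. Applying Lemma \ref{lem:purity} to the branch point $1$, we see that
$I_Z\ne1$. Say that $b$ is \emph{trivial} if
\[\nu_{I_Z}(D_Z)=1;\]
by Proposition \ref{prop:nu}(1) this does not depend on the choice of $Z$.

Let $D_1$ be the kernel of $\nu_{I_Z}$ on $D_Z$. By Lemma \ref{lem:null}, the
cover $Z/D_1\to Z/D_Z$, which has degree prime to $p$, is unramified outside $t=0$
and $t=\infty$. If $s(b)\ne0$ then it is also unramified at $\infty$, so $b$ is
trivial.

Suppose that $b$ specialises to $b'$, and let $Z'$ be as in Lemma
\ref{lem:specialise}. By part (2) of that lemma we have
$\nu_{I_Z}(D_Z)=\nu_{I_Z}(D_{Z'})$. By part (1) and Proposition \ref{prop:nu}(2),
the homomorphisms $\nu_{I_Z}$ and $\nu_{I_{Z'}}$ have the same kernel on $D_{Z'}$.
So $b$ is trivial if and only if $b'$ is. As $\Bbar$ is Noetherian, the trivial
points form a union of connected components, and Proposition
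\ref{prop:family}(3) shows that every point of $\Bbar$ is trivial.

Finally, let $\beta$ and $Z$ be as in Proposition \ref{prop:family}(2), so that
$D_Z=\langle g,x\rangle\subset S\rtimes\langle g\rangle$. Put $D_1=D_Z\cap S$. As
$x\in D_1$, the cover $Z/D_1\to\PP^1$ is unramified outside $0$ and $\infty$.
Apply Lemma \ref{lem:specialise} to a specialisation $b'\in\Bbar$ of $\beta$. We
obtain a central component $Z'$ with $D_{Z'}\subset S\rtimes\langle g\rangle$, and
an element $a\in D_{Z'}$ with $aS=gS$. The $p$-group $I_{Z'}$ lies in $S$, and $a$
normalises both groups. Since $b'$ is trivial,
\[\nu_S(g)=\nu_S(a)\sim\nu_{I_{Z'}}(a)=1,\]
and so $c\in R$.
\end{proof}

This completes the induction, and we have shown:

\begin{thm}\label{thm:tails}
The statement $(\mathrm{T}_G)$ holds for every finite group $G$.
\end{thm}
\begin{proof}
Given $g$ and $c$, Lemma \ref{lem:some} provides a tail of type $(S,c';g)$ with
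$c'^{-1}c\in W_0$. Now apply Proposition \ref{prop:R} and Lemma \ref{lem:group}.
\end{proof}

\section{The inertia conjecture}\label{main}
\subsection{}
One more application of Proposition \ref{prop:patch} gives connected covers of an
arbitrary curve. We state the result with all of its hypotheses.

\begin{thm}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $p$, let $X$ be a
smooth projective connected curve of genus $\gamma$ over $k$, and let
$x_0,\dots,x_r$ be distinct points of $X$, where $r\ge0$. Let $G$ be a finite
group with Sylow $p$-subgroup $S$, and let $g_0,\dots,g_r$ be elements of $G$ of
order prime to $p$, with $g_0$ normalising $S$. Then the following are equivalent.
\begin{enumerate}
\item There is a connected $G$-cover of $X$ which is unramified outside
$x_0,\dots,x_r$, which is tamely ramified at $x_i$ with generator $g_i$ for
$1\le i\le r$, and which has inertia group $S\rtimes\langle g_0\rangle$ and type
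$(S,g_0S)$ at $x_0$.
\item The group $G/p(G)$ has generators
$a_1,b_1,\dots,a_\gamma,b_\gamma,h_0,\dots,h_r$, with each $h_i$ conjugate to the
image of $g_i$, such that
$[a_1,b_1]\cdots[a_\gamma,b_\gamma]h_0\cdots h_r=1$.
\end{enumerate}
\end{thm}
\begin{proof}
That (1) implies (2) follows from Grothendieck's theorem, applied to the quotient
of the cover by $p(G)$.

Assume (2). Lift the $a_j$ and $b_j$ to $W=N_G(S)/S$, and lift each $h_i$ to an
element $c_i\in W$, choosing $c_0$ to be conjugate to $g_0S$. Put $c_{r+1}=1$.
There is a unique $c_{r+2}\in W$ such that the lifted elements, together with
$c_{r+1}$ and $c_{r+2}$, satisfy the relation \eqref{eq:relation}, and it lies in
$W_0$. Choose two further points $x_{r+1}$ and $x_{r+2}$ of $X$. By Grothendieck's
theorem there is a homomorphism
\[\psi:\pi_1(X\setminus\{x_0,\dots,x_{r+2}\})\to W\]
with generator $c_i$ at $x_i$ for each $i$, whose image maps onto $G/p(G)$.

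Theorem \ref{thm:tails}, applied to suitable conjugates of the $g_i$, gives tails
$T_i$ of type $(S,c_i;g_i)$ for $1\le i\le r$. It also gives a tail $T_{r+2}$ of
type $(S,c_{r+2};1)$. By Raynaud's theorem, there is a connected $p(G)$-cover of
$\PP^1$ which is unramified outside $\infty$. Pull it back by $t\mapsto t^m$,
where $m$ is the prime-to-$p$ part of the ramification index. It remains
connected, as $p(G)$ has no non-trivial quotient of order prime to $p$, and its
inertia groups become $p$-groups. We thus obtain a tail $T_{r+1}$ of type
$(S,1;1)$ with monodromy group $p(G)$.

Apply Proposition \ref{prop:patch} with $Q=Q'=S$. The resulting cover is
unramified at $x_{r+1}$ and $x_{r+2}$, and has the required behaviour at
$x_0,\dots,x_r$. Its monodromy group contains $p(G)$ and maps onto $G/p(G)$, so
the cover is connected.
\end{proof}

\begin{corollary}\label{cor:sylow}
Let $G$ be a quasi-$p$ group, and let $I=S\rtimes C$ be a subgroup of $G$, where
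$S$ is a Sylow $p$-subgroup of $G$ and $C$ is cyclic. Then there is a connected
\'etale Galois cover of $\A^1_k$ with group $G$, for which $I$ is the inertia group
at a point above $\infty$.
\end{corollary}
\begin{proof}
In Theorem \ref{thm:main}, take $X=\PP^1$, $r=0$, and let $g_0$ generate $C$.
Condition (2) holds because $G/p(G)$ is trivial.
\end{proof}

\begin{corollary}\label{cor:once}
Abhyankar's inertia conjecture holds for every quasi-$p$ group whose order is not
divisible by $p^2$.
\end{corollary}
\begin{proof}
If the conjugates of a $p$-subgroup generate such a group, then that subgroup is a
Sylow subgroup, so this follows from Corollary \ref{cor:sylow}.
\end{proof}

Thus the conjecture holds for a finite simple group at every prime which divides
its order exactly once. For example, it holds for $A_d$ whenever $5\le p\le d<2p$.

\begin{rem}\label{rem:limits}
Our argument does not treat inertia groups $P\rtimes C$ with $P$ smaller than a
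Sylow subgroup. We have no upper bound for the groups $I_Z$ occurring in a model,
and Lemma \ref{lem:climb} can only enlarge the wild inertia. For results on
smaller $P$ when $C=1$ and $G$ is an alternating group, see \cite{dk}. We also
have no control over the conductors of the covers that we construct.
\end{rem}

\end{document}
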